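\documentclass[leqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{hyp}[theorem]{Assumption}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\def\R{{\mathbb R}}
\def\O{\mathcal O}
\def\B{\mathcal B}
\def\G{\mathcal G}
\def\mean{\mathfrak m}
\def\dd{\mathrm d}
\def\d{\partial}
\def\eps{\varepsilon}
\def\le{\leqslant}
\def\ge{\geqslant}
\def\<{\langle}
\def\>{\rangle}
\DeclareMathOperator{\Op}{Op}
\DeclareMathOperator{\DIV}{div}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\RE}{Re}
\DeclareMathOperator{\IM}{Im}
\numberwithin{equation}{section}

\begin{document}

\title[Quantum particles with logarithmic repulsion]{Asymptotic completeness for quantum particles with logarithmic repulsion}
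\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We describe the large time behavior of $N$ quantum particles whose pair potentials have a repulsive logarithmic tail, as for like charges in the plane. The logarithm may be perturbed by potentials of any sign and size, decaying like an arbitrarily small power. We construct a modified wave operator and prove that it is unitary. Every state expands at the rate $t\sqrt{2\ln t}$, and its rescaled density concentrates on central configurations with no unstable direction.
\end{abstract}

\maketitle

\section{Introduction}

The relative motion of $N\ge2$ quantum particles in $\R^d$, $d\ge1$, with masses $m_i>0$, is governed by
\begin{equation}\label{eq:H}
i\d_tu=Hu,\qquad H=-\frac12\Delta+\sum_{i<j}V_{ij}(x_i-x_j),
\end{equation}
on the space $X=\{x\in(\R^d)^N:\ \sum m_ix_i=0\}$, with the scalar product $x\cdot y=\sum m_i\,x_i\cdot y_i$. For short-range potentials, asymptotic completeness is due to Sigal and Soffer \cite{SS}; see also \cite{Graf}. The long-range case was treated by Enss \cite{Enss} for $N=3$, and by Derezi\'nski for all $N$. For smooth potentials, the result is the following.

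\begin{theorem}[From \cite{Der}]\label{theo:der}
Suppose that the $V_{ij}$ are real, and that $|\d^\alpha V_{ij}(\xi)|\le C_\alpha\<\xi\>^{-\mu-|\alpha|}$ for all $\alpha$, with $\mu>\sqrt3-1$. Then the modified channel wave operators exist and are complete: every solution of \eqref{eq:H} is asymptotically a superposition of bound clusters which move freely, up to a phase correction.
\end{theorem}

In this setting $x/t$ has a limiting law, and every probability density on $X$ occurs as such a law. A restriction on $\mu$ is needed. Gérard \cite{Ge} reached $\mu>1/2$ for three particles under additional conditions, while Yafaev \cite{Ya96} gave three-body counterexamples for $\mu<1/2$.
\smallbreak

The Coulomb potential of the plane lies outside this theory, since it does not decay at all. In this paper we consider
\begin{equation}\label{eq:Vij}
V_{ij}(\xi)=-c_{ij}\ln|\xi|+U_{ij}(\xi),\qquad c_{ij}>0,
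\end{equation}
where $U_{ij}$ decays like $|\xi|^{-\mu}$ for some $\mu>0$. For $d=2$, this describes like charges subject to further forces, which may be strongly attractive at finite distance. The Hamiltonian is unbounded from below, the conserved energy does not control the velocities, and the interaction between two clusters grows as they separate.

Completeness is known for repulsive short-range pair potentials \cite{La}, and for $N$ particles with decaying interactions in a constant electric field \cite{HMS}. For one particle in a growing repulsive potential, we refer to \cite{BCHM,It}. For one particle in a potential homogeneous of degree zero, the motion follows critical directions, and the unstable ones carry no state \cite{He,HS,HMV}. We know of no completeness result for \eqref{eq:Vij} with $N\ge3$, even when $U_{ij}=0$. Here is an informal version of what we prove; see Theorems~\ref{theo:AC} and~\ref{theo:shape} for complete statements.

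\begin{theorem}\label{theo:rough}
For all $N$, $d$, all masses and all $\mu>0$, the system \eqref{eq:H}--\eqref{eq:Vij} is asymptotically complete, and no bound cluster survives. For every normalized $u_0\in L^2(X)$, the law of $x/(t\sqrt{2\ln t})$ in the state $e^{-itH}u_0$ converges as $t\to\infty$. The limit is carried by those critical points of
\begin{equation}\label{eq:W}
W(y)=\frac12\sum_im_i|y_i|^2-\sum_{i<j}c_{ij}\ln|y_i-y_j|
\end{equation}
at which $\nabla^2W\ge0$.
\end{theorem}

Thus, unlike in Theorem~\ref{theo:der}, the possible asymptotic shapes are very few. For instance, three identical charges in the plane always end up forming an equilateral triangle.
\smallbreak

The proof has two parts. The first one shows that the pseudo-conformal energy is dissipated, up to an error due to close encounters. This error vanishes in the mean, because no subsystem has a bound state. As a result, \emph{along a sequence of times}, all mutual distances are much larger than $t$, and the momentum is close to $x/t$. The second part shows that a state which has reached this region of phase space stays there. It relies on a Lyapunov function for the smallest mutual distance. No Mourre estimate and no rate of local decay are needed. In the final region the evolution is semi-classical, and in the time $\ln\ln t$ the rescaled trajectories follow the gradient flow of $W$.

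Several of our tools are borrowed. The scale $t\sqrt{\ln t}$ appears in \cite{DR} for the planar Vlasov--Poisson system. The time $\ln\ln t$, in which the rescaled evolution becomes dissipative, is used in \cite{CG} for the logarithmic Schr\"odinger equation and in \cite{CCH} for isothermal fluids. The pseudo-conformal law was applied to classical repulsive Coulomb particles in $\R^3$ in \cite{Rein}. Modifiers in the position representation come from \cite{Ya80,DG}, and propagation observables are used as in \cite{SS,Graf}. The absence of eigenvalues is proved by the method of \cite{FH}.
\smallbreak

Section~\ref{sec:main} defines the comparison dynamics and states the results. In Section~\ref{sec:classical} we study the classical trajectories, construct the wave operator, and reduce both theorems to its surjectivity. Surjectivity is proved in Section~\ref{sec:complete}. The two appendices deal with eigenvalues and with the perturbed gradient flow.

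\section{Modified wave operator and large time behavior}\label{sec:main}

We write $n=\dim X$, $x_{ij}=x_i-x_j$, and $\delta(x)=\min_{i<j}|x_{ij}|$. The following assumption is in force throughout.

\begin{hyp}[Pair potentials]\label{hyp}
The $V_{ij}$ are given by \eqref{eq:Vij}, where $U_{ij}\in C^1(\R^d\setminus\{0\};\R)$ and $|\xi||\nabla U_{ij}(\xi)|$ is bounded. There exist $\mu\in(0,1]$ and $R_0\ge1$ such that $U_{ij}$ is smooth for $|\xi|>R_0$, and satisfies there
\[
|\d^\alpha U_{ij}(\xi)|\le C_\alpha|\xi|^{-\mu-|\alpha|}\quad\text{for all }\alpha.
\]
\end{hyp}

This covers point charges, as well as smeared ones such as $V_{ij}=-c_{ij}\ln\<\xi\>$. Set
\[
V_0(x)=-\sum_{i<j}c_{ij}\ln|x_{ij}|,\quad U(x)=\sum_{i<j}U_{ij}(x_{ij}),\quad V=V_0+U,\quad\kappa=\sum_{i<j}c_{ij},
\]
so that $V_0(\lambda x)=V_0(x)-\kappa\ln\lambda$. With $\ell(x)=\sum(1+\ln_-|x_{ij}|)$ and $b(x)=\sum\<x_{ij}\>^{-\mu}$, we have
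\begin{equation}\label{eq:Vbounds}
\begin{gathered}
|U|\le C\ell,\qquad |V|\le C(\ell+\ln\<x\>),\qquad V\le C\ell-c\ln\<x\>,\\
\sum|x_{ij}||\nabla U_{ij}(x_{ij})|\le Cb.
\end{gathered}
\end{equation}
Since $\ln_-|\xi|\in L^p(\R^d)$ for all finite $p$, the function $\ell$ is $\Delta$-bounded with relative bound zero.

It follows that $\mathcal N=H+|x|^2+C\ge1$ is self-adjoint on
\[
\Sigma^2=\{u\in H^2(X):\ |x|^2u\in L^2(X)\},
\]
with core $C_c^\infty(X)$. The commutator $[H,\mathcal N]=-2x\cdot\nabla-n$ is bounded by $\mathcal N$, both as a form and as an operator. By Nelson's commutator theorem \cite[Theorem~X.37]{RS}, $H$ is essentially self-adjoint on $C_c^\infty(X)$. Gronwall's lemma, applied to $\|\mathcal N(1+\eps\mathcal N)^{-1}e^{-itH}u_0\|$, shows that $e^{-itH}$ restricts to a strongly continuous group on $\Sigma^2$. Here and below, $\|\cdot\|$ is the $L^2$-norm.

\subsection{The comparison dynamics}

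For $t\ge1$, we change the unknown function according to
\begin{equation}\label{eq:uv}
u(t,x)=(\mathcal M_tv(t))(x):=t^{-n/2}\,e^{i|x|^2/(2t)+i\kappa(t\ln t-t)}\,v(t,x/t).
\end{equation}
With $z=x/t$, equation \eqref{eq:H} becomes
\begin{equation}\label{eq:v}
i\d_tv=-\frac1{2t^2}\Delta v+\big(V_0(z)+U(tz)\big)v.
\end{equation}
Fix $\zeta\in C^\infty(\R^d;[0,1])$, equal to $0$ for $|\xi|\le1/2$ and to $1$ for $|\xi|\ge1$. For $R>2R_0$, let
\[
\tilde V(t,z)=-\kappa\ln R+\sum_{i<j}\zeta\Big(\frac{z_{ij}}R\Big)\Big(-c_{ij}\ln\frac{|z_{ij}|}R+U_{ij}(tz_{ij})\Big).
\]
This function agrees with the potential of \eqref{eq:v} when $\delta(z)\ge R$. Uniformly in $t\ge1$ and $R$,
\begin{equation}\label{eq:Vtilde}
|\nabla^k\tilde V(t,z)|\le C_k(R+\delta(z))^{-k},\qquad k\ge1.
\end{equation}
Because of these bounds, the equation
\begin{equation}\label{eq:vtilde}
i\d_tv=\tilde H(t)v,\qquad\tilde H(t)=-\frac1{2t^2}\Delta+\tilde V(t,z),
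\end{equation}
has a unitary propagator $\tilde{\mathcal U}(t)$, $\tilde{\mathcal U}(1)=1$, which preserves the Schwartz class (apply \cite{Fu} in the time variable $1-1/t$). If $\phi$ solves
\begin{equation}\label{eq:HJ}
t\d_t\phi+\phi+\tfrac12|\nabla\phi|^2+\tilde V=0,\qquad\phi(1,\cdot)=0,
\end{equation}
then $e^{it\phi}w$ solves \eqref{eq:vtilde} if and only if, with $\nu=1$,
\begin{equation}\label{eq:amp}
\d_tw+\frac1t\Big(\nabla\phi\cdot\nabla w+\frac12w\Delta\phi\Big)=\frac{i\nu}{2t^2}\Delta w.
\end{equation}

\begin{lemma}\label{lem:HJ}
If $R$ is large enough, \eqref{eq:HJ} has a smooth solution on $[1,\infty)\times X$, with $|\nabla^k\phi|\le C/R\le1/2$ for $1\le k\le4$. For $\nu\in\{0,1\}$ and Schwartz data, the solution of \eqref{eq:amp} satisfies $\|w(t)\|_{H^2}\le t^{1/2}\|w(1)\|_{H^2}$.
\end{lemma}

\begin{proof}
The method of characteristics gives a smooth solution as long as $\nabla^2\phi$ is bounded. Let $m(t)$ be the supremum of $|\nabla^k\phi|$ over $2\le k\le4$ and $[1,t]\times X$. For $1\le|\alpha|\le4$,
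\[
(t\d_t+\nabla\phi\cdot\nabla+1)\d^\alpha\phi=-\d^\alpha\tilde V+\O(m^2).
\]
Integrating along characteristics, we get $|\d^\alpha\phi|\le C/R+Cm^2$. Since $m(1)=0$, a continuity argument proves the first claim. Differentiating \eqref{eq:amp} twice, we then find $\frac{\dd}{\dd t}\|w\|_{H^2}\le\frac C{Rt}\|w\|_{H^2}$, which gives the second one.
\end{proof}

From now on $R$ is fixed, and constants may depend on it. Define diffeomorphisms $Z_t$ of $X$, and unitary operators $T_t$, by
\[
t\d_tZ_t=\nabla\phi(t,Z_t),\quad Z_1(z)=z,\qquad T_tf=\big(|\det\nabla Z_t|^{-1/2}f\big)\circ Z_t^{-1}.
\]
Thus $T_tf$ solves \eqref{eq:amp} with $\nu=0$. The comparison dynamics, and the set of labels of the trajectories along which all the particles separate, are
\[
\mathcal U_0(t)f=\mathcal M_t\big(e^{it\phi(t)}T_tf\big),\qquad
\B=\{z\in X:\ \delta(Z_t(z))\to\infty\text{ as }t\to\infty\}.
\]
We will see that $\B$ is open and nonempty. We regard $L^2(\B)$ as a subspace of $L^2(X)$.

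\subsection{Main results: completeness and asymptotic shape}

\begin{theorem}\label{theo:AC}
Under Assumption~\ref{hyp}, the following holds.
\begin{enumerate}
\item[(a)] The limit $\Omega f=\lim_{t\to\infty}e^{itH}\mathcal U_0(t)f$ exists for every $f\in L^2(\B)$, and $\Omega:L^2(\B)\to L^2(X)$ is unitary. In other words, for every $u_0\in L^2(X)$ there is a unique $f\in L^2(\B)$ such that
\[
\|e^{-itH}u_0-\mathcal U_0(t)f\|\to0\quad\text{as }t\to\infty.
\]
\item[(b)] $\Omega^*H\Omega$ is the multiplication by a smooth surjective function $E:\B\to\R$ without critical points. In particular, the spectrum of $H$ is $\R$, and it is purely absolutely continuous.
\end{enumerate}
\end{theorem}

Let $\mathcal C$ be the set of critical points of $W=|y|^2/2+V_0$ in $\{\delta>0\}$. These are the \emph{central configurations}. Let $\mathcal C_+=\{y\in\mathcal C:\nabla^2W(y)\ge0\}$.

\begin{theorem}\label{theo:shape}
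Under Assumption~\ref{hyp}, there is a measurable map $Y:\B\to\mathcal C$ with the following properties.
\begin{enumerate}
\item[(a)] For every bounded continuous function $g$ on $X$,
\[
e^{itH}g\Big(\frac x{t\sqrt{2\ln t}}\Big)e^{-itH}\to\Omega\,(g\circ Y)\,\Omega^*\quad\text{strongly as }t\to\infty.
\]
\item[(b)] $Y(z)\in\mathcal C_+$ for almost every $z\in\B$.
\item[(c)] For every neighborhood $\mathcal V$ of a local minimizer of $W$, the set $Y^{-1}(\mathcal V)$ has nonempty interior.
\end{enumerate}
\end{theorem}

The limiting law in Theorem~\ref{theo:rough} is therefore the image of $|\Omega^*u_0|^2\dd z$ under $Y$. By (c), every local minimizer which is isolated in $\mathcal C$ up to rotations is the asymptotic shape of an infinite-dimensional space of states.

\begin{corollary}\label{cor}
Suppose that $m_i=c_{ij}=1$ for all $i,j$, and let $\|u_0\|=1$.
\begin{enumerate}
\item[(i)] If $d=1$, the limiting law is carried by the $N!$ orderings of the zeros of the Hermite polynomial $H_N$.
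\item[(ii)] If $d\ge2$ and $N=3$, then $|x_{ij}|/(t\sqrt{6\ln t})\to1$ in probability, for each of the three pairs.
\end{enumerate}
\end{corollary}

\begin{proof}
For $d=1$, critical points solve $y_i=\sum_{j\ne i}1/y_{ij}$. Following Stieltjes, this means that $P(\xi)=\prod(\xi-y_i)$ solves $P''-2\xi P'+2NP=0$, whence (i). For $N=3$ we have $W=\sum(r_{ij}^2/6-\ln r_{ij})$, where $r_{ij}=|y_{ij}|$. Near a non-collinear configuration the $r_{ij}$ vary independently, so criticality means $r_{ij}=\sqrt3$. By the first computation, at a collinear critical point the middle particle is at distance $\sqrt{3/2}<\sqrt3$ from the other two. Moving it off the line decreases $W$ at second order, so this point is not in $\mathcal C_+$.
\end{proof}

\begin{remark}
The exponent $\sqrt3-1$ plays no role here, however small the $c_{ij}$ are. On the other hand, the positivity of all the $c_{ij}$ is essential to the proof. Charges of both signs can form bound clusters, and we do not treat that case.
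\end{remark}

\begin{remark}
Complex conjugation gives the same results as $t\to-\infty$, hence a unitary scattering operator on $L^2(\B)$.
\end{remark}

\section{From classical trajectories to Theorem~\ref{theo:shape}}\label{sec:classical}

\subsection{Explicit trajectories}

Suppose for a moment that $U=0$. If $y\in\mathcal C$, then $x(t)=\tau(t)y$ solves $\ddot x=-\nabla V_0(x)$ as soon as $\ddot\tau=1/\tau$. Then $\dot\tau^2-2\ln\tau$ is constant, and $\tau\sim t\sqrt{2\ln t}$. This accounts for the scale in Theorem~\ref{theo:shape}, and suggests that $\delta(Z_t)$ should grow like $\sqrt{\ln t}$. To prove it, we must rule out that two particles are pushed together by the others.

\subsection{A Lyapunov function for the smallest distance}

A \emph{cluster} is a set $a\subset\{1,\dots,N\}$ with at least two elements. Let $\bar x_a$ be its center of mass. Define $x^a\in X$ by $x^a_i=x_i-\bar x_a$ for $i\in a$, and $x_i^a=0$ otherwise. The map $x\mapsto x^a$ is the orthogonal projection onto a subspace $X^a$, and $|x^a|$ is comparable to $\max_{i,j\in a}|x_{ij}|$. Set
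\[
\delta_a(x)=\min\{|x_{ik}|:\ i\in a,\ k\notin a\},
\]
with $\delta_a=\infty$ if $a$ contains all the particles.

\begin{lemma}\label{lem:cover}
There is $C_0$ with the following property. Let $\rho:(0,\infty)\to(0,\infty)$ be any function, $r_0>0$, and $r_{k+1}=C_0(r_k+\rho(r_k))$. If $|x^a|\le r_0$, there exist $k\le N$ and a cluster $a'\supset a$ such that $|x^{a'}|\le r_k$ and $\delta_{a'}(x)\ge\rho(r_k)$.
\end{lemma}

\begin{proof}
If $|x^a|\le r_k$ and $\delta_a(x)<\rho(r_k)$, add the nearest particle to $a$. The new cluster $a'$ satisfies $|x^{a'}|\le r_{k+1}$. This can be repeated at most $N-2$ times.
\end{proof}

Away from collisions,
\begin{equation}\label{eq:virialcluster}
-z^a\cdot\nabla V_0(z)=\sum_{i<j,\ i,j\in a}c_{ij}+\O\Big(\frac{|z^a|}{\delta_a(z)}\Big).
\end{equation}
We fix $L$ so large that this quantity is bounded below by a positive constant whenever $\delta_a(z)\ge L|z^a|$. In that case we call $a$ \emph{isolated} at $z$.

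\begin{lemma}\label{lem:Phi}
There exist $\lambda_a\ge1$ and $\eps_0,c>0$ such that
\[
\Phi(z)=\sum_a\lambda_a|z^a|^{-2}
\]
has the following property. If $\delta(z)>0$ and $F\in X$ satisfies $|F+\nabla V_0(z)|\le\eps_0/\delta(z)$, then $F\cdot\nabla\Phi(z)\le-c\,\Phi(z)^2$.
\end{lemma}

\begin{proof}
Take $\lambda_a=\Lambda^{2^{|a|}}$ with $\Lambda\ge1$. Until $\Lambda$ is chosen, constants do not depend on it. Fix $z$, and let $P$ be the sum of $\lambda_a|z^a|^{-4}$ over the isolated clusters. By Lemma~\ref{lem:cover} with $\rho(r)=Lr$, every cluster $a$ is contained in an isolated cluster $a'$ with $|z^{a'}|\le C|z^a|$. Applying this to the closest pair, we get $\delta^{-4}\le CP$. If $a$ is not isolated, then $a'\ne a$, so $\lambda_{a'}\ge\lambda_a^2$ and $\lambda_a^2|z^a|^{-4}\le CP$. For such a cluster,
\[
\lambda_a|z^a|^{-3}\delta^{-1}\le C\lambda_a^{-1/2}P\le C\Lambda^{-2}P.
\]
In view of \eqref{eq:virialcluster} and $\delta_a\ge\delta$,
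\[
\nabla\Phi\cdot\nabla V_0=2\sum_a\lambda_a|z^a|^{-4}(-z^a\cdot\nabla V_0)\ge(c-C\Lambda^{-2})P.
\]
We fix $\Lambda$ large, and obtain $\nabla\Phi\cdot\nabla V_0\ge c\,\delta^{-4}$. The lemma follows, since
\begin{equation}\label{eq:Phibounds}
c\,\delta^{-2}\le\Phi\le C\delta^{-2},\qquad|\nabla^k\Phi|\le C_k\delta^{-2-k}.
\end{equation}
\end{proof}

We set $\Phi=+\infty$ at collisions. The next lemma allows us to take $F=\nabla\phi$.

\begin{lemma}\label{lem:phiasympt}
For $k=1,2$, $t\ge1$ and $\delta=\delta(z)\ge2R$,
\[
|\nabla^k\phi(t,z)+\nabla^kV_0(z)|\le C\delta^{-k}\big(\delta^{-\mu}+t^{-1}\big).
\]
\end{lemma}

\begin{proof}
For $0\le\sigma\le\ln t$, let $z_\sigma$ be the position at time $te^{-\sigma}$ of the characteristic through $(t,z)$. Then $|z_\sigma-z|\le\sigma$, hence
\begin{equation}\label{eq:peetre}
R+\delta(z)\le C(1+\sigma)(R+\delta(z_\sigma)).
\end{equation}
Let $M=\nabla^2\phi$ and $\mathcal D=t\d_t+\nabla\phi\cdot\nabla$. Differentiating \eqref{eq:HJ} yields
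\[
(\mathcal D+1)\nabla\phi=-\nabla\tilde V,\qquad(\mathcal D+1)M=-\nabla^2\tilde V-M^2.
\]
Since $|M|\le1/2$, we infer from \eqref{eq:Vtilde} and \eqref{eq:peetre} that, for every $z\in X$,
\[
|M(t,z)|\le\int_0^{\ln t}e^{-\sigma/2}|\nabla^2\tilde V(te^{-\sigma},z_\sigma)|\,\dd\sigma\le C(R+\delta(z))^{-2}.
\]
Using \eqref{eq:peetre} again for the term $M^2$, we get for $k=1,2$
\[
\nabla^k\phi(t,z)=-\int_0^{\ln t}e^{-\sigma}\nabla^k\tilde V(te^{-\sigma},z_\sigma)\,\dd\sigma+\O(\delta^{-4}).
\]
If $\sigma\le c\delta$ with $c$ small, all mutual distances are at least $\delta/2\ge R$ on the segment $[z,z_\sigma]$. Therefore
\[
|\nabla^k\tilde V(te^{-\sigma},z_\sigma)-\nabla^kV_0(z)|\le C(\sigma\delta^{-k-1}+\delta^{-k-\mu}).
\]
The range $\sigma\ge c\delta$ contributes $\O(e^{-c\delta})$, and $\int_0^{\ln t}e^{-\sigma}\dd\sigma=1-1/t$.
\end{proof}

By the last two lemmas, there exist $\eta_0>0$ and $t_0\ge1$ such that on
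\[
\G=\{z\in X:\ \Phi(z)<\eta_0\}
\]
we have $\delta\ge2R$, and $\nabla\phi\cdot\nabla\Phi\le-c\,\Phi^2$ for $t\ge t_0$. A trajectory which is in $\G$ at some time $t_1\ge t_0$ thus stays there, and satisfies $1/\Phi(Z_t)\ge1/\eta_0+c\ln(t/t_1)$. Hence
\begin{equation}\label{eq:B}
\B=\bigcup_{t\ge t_0}Z_t^{-1}(\G),
\end{equation}
an increasing union of nonempty open sets. Moreover $|\nabla\phi|\le C/\delta$ on $\G$. So for $z$ in a compact subset of $\B$ and $t$ large,
\begin{equation}\label{eq:growth}
\delta(Z_t(z))\ge c\sqrt{\ln t},\qquad|Z_t(z)|\le C\sqrt{\ln t}.
\end{equation}

\subsection{Construction of the wave operator}

\begin{proposition}\label{prop:exist}
The limit $\Omega$ exists, and is an isometry from $L^2(\B)$ into $L^2(X)$. There is a smooth surjective function $E:\B\to\R$, without critical points, such that $e^{-ihH}\Omega=\Omega e^{-ihE}$ for all $h\in\R$.
\end{proposition}

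\begin{proof}
Let $f\in C_c^\infty(\B)$. For large $t$, the function $e^{it\phi}T_tf$ is supported in $\G$. It therefore solves \eqref{eq:v} up to the error $(2t^2)^{-1}e^{it\phi}\Delta T_tf$, which is $\O(t^{-3/2})$ in $L^2$ by Lemma~\ref{lem:HJ}. Cook's argument and density give the first claim.

Write $\mathcal U_0(t)f=e^{iS}A$, where
\[
S(t,x)=\frac{|x|^2}{2t}+\kappa(t\ln t-t)+t\phi\Big(t,\frac xt\Big),\qquad A(t,x)=t^{-n/2}(T_tf)\Big(\frac xt\Big).
\]
In the region $\delta(x)>Rt$, equation \eqref{eq:HJ} says that
\[
\mathsf e:=-\d_tS=\tfrac12|\nabla S|^2+V,\quad\text{hence}\quad\d_t\mathsf e+\nabla S\cdot\nabla\mathsf e=0.
\]
The curves $tZ_t(z)$ are the integral curves of $\nabla S$. Thus $\mathsf e(t,tZ_t(z))$ is independent of $t$ for $t$ large, locally uniformly in $z\in\B$. Call this value $E(z)$. We have
\begin{equation}\label{eq:grade}
t\,\nabla\mathsf e(t,tz)=(1+\nabla^2\phi)(z+\nabla\phi)+\nabla\tilde V,
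\end{equation}
which does not vanish for large $|z|$. So $E$ has no critical point. Next, fix $y$ with $\delta(y)>0$ and $|y|^2=\kappa$. For $1/2\le\lambda\le2$ and $t$ large, $z=\lambda\sqrt{2\ln t}\,y$ lies in $\G$, and
\[
\mathsf e(t,tz)=(\lambda^2-1)\kappa\ln t+\O(\sqrt{\ln t}).
\]
Hence $E$ is onto.

Finally, \eqref{eq:growth} and Lemma~\ref{lem:HJ} give $\|\d_tA\|\le Ct^{-1/2}\sqrt{\ln t}$. By \eqref{eq:grade}, for fixed $h$ and $x\in\supp A(t)$,
\[
S(t+h,x)-S(t,x)=-h\,\mathsf e(t,x)+\O(t^{-1}\ln t).
\]
Thus $\mathcal U_0(t+h)f-\mathcal U_0(t)(e^{-ihE}f)\to0$ in $L^2$, which is the intertwining relation.
\end{proof}

Theorem~\ref{theo:AC} is now reduced to the surjectivity of $\Omega$.

\subsection{Proof of Theorem~\ref{theo:shape}}

For $t>1$, define $s$ and $y$ by
\[
e^s=\sqrt{2\ln t},\qquad y(s;z)=e^{-s}Z_t(z).
\]
Since $\nabla V_0$ is homogeneous of degree $-1$,
\begin{equation}\label{eq:gradflow}
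\frac{\dd y}{\dd s}=-\nabla W(y)+r(s,y),\qquad r(s,y)=e^s\big(\nabla\phi+\nabla V_0\big)(t,e^sy).
\end{equation}
By Lemma~\ref{lem:phiasympt}, on each compact subset of $\{\delta>0\}$ and for $s$ large,
\begin{equation}\label{eq:r}
|r|+|\nabla_yr|\le Ce^{-\mu s}.
\end{equation}
By \eqref{eq:growth}, $y(s;z)$ eventually stays in such a compact set when $z\in\B$. From these facts we deduce in Appendix~\ref{sec:ODE}:

\begin{lemma}\label{lem:ODE}
For every $z\in\B$, $y(s;z)$ converges as $s\to\infty$ to a point $Y(z)\in\mathcal C$. The map $Y$ has properties {\rm(b)} and {\rm(c)} of Theorem~\ref{theo:shape}.
\end{lemma}

The operator $\mathcal U_0(t)^*g\big(x/(t\sqrt{2\ln t})\big)\mathcal U_0(t)$ is the multiplication by $g(y(s;\cdot))$. By dominated convergence, it tends to $g\circ Y$ strongly on $L^2(\B)$. Together with Theorem~\ref{theo:AC}, this gives point (a).\qed

\section{On the range of the wave operator}\label{sec:complete}

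The range of $\Omega$ is closed. It is therefore enough to show that it contains every $u_0\in\Sigma^2$ with $\|u_0\|=1$. We fix such a datum, set $u(t)=e^{-itH}u_0$, and define $v$ by \eqref{eq:uv}.

\subsection{A priori estimates}

We use the notation
\[
K(t)=\frac1{2t^2}\|\nabla v\|^2=\frac12\Big\|\Big(-i\nabla-\frac xt\Big)u\Big\|^2,\qquad b_u(t)=\int b\,|u|^2\,\dd x,
\]
and, for a nonnegative function $h$,
\[
\mean(h)=\limsup_{T\to\infty}\frac1{\ln T}\int_1^Th(t)\,\frac{\dd t}t.
\]
The virial identities below involve smooth vector fields $\Theta$ with $|\Theta_i(x)-\Theta_j(x)|\le C|x_{ij}|$. For such a field, $\Theta\cdot\nabla V$ is bounded. Integration by parts across collisions is then legitimate, also for $d=1$, as one sees by inserting $\prod\zeta(x_{ij}/\eps)$ and letting $\eps\to0$. The commutator identities so obtained on $C_c^\infty(X)$ extend to $\Sigma^2$ by density.

\subsubsection{Pseudo-conformal estimate}

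\begin{lemma}\label{lem:energy}
We have $K(t)=\O(\ln t)$ as $t\to\infty$, and $\mean(K)\le C\,\mean(b_u)<\infty$.
\end{lemma}

\begin{proof}
Let $I=\|xu\|^2$ and $Q=\IM\int\bar u\,x\cdot\nabla u$. Then $\dot I=2Q$ and $\dot Q=\|\nabla u\|^2+\kappa-\int x\cdot\nabla U|u|^2$. Hence
\[
\mathcal E:=K+\int V_0|v|^2\dd z+\int U|u|^2\dd x=\<u,Hu\>-\frac Qt+\frac I{2t^2}+\kappa\ln t
\]
satisfies
\[
t\dot{\mathcal E}=-2K+\int x\cdot\nabla U|u|^2\le-2K+Cb_u.
\]
Since $\|\nabla|u|\|^2\le2K$, \eqref{eq:Vbounds} gives $\int|U||u|^2\le K/2+C$. By Jensen's inequality, $\int V_0|v|^2\ge-\kappa\ln\|zv\|-C$. Finally, $t\frac{\dd}{\dd t}\|zv\|\le\sqrt{2K}\le1+K$. With $\mathcal K(T)=\int_1^TK\,\dd t/t$, we obtain
\[
\tfrac12K(T)+2\mathcal K(T)\le C+\kappa\ln\big(C+\ln T+\mathcal K(T)\big)+C\int_1^Tb_u\frac{\dd t}t.
\]
Therefore $K(T)+\mathcal K(T)\le C\ln(2+\ln T)+C\int_1^Tb_u\,\dd t/t$. As $b$ is bounded, the lemma follows.
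\end{proof}

\subsubsection{Close encounters}

The following result is proved in Appendix~\ref{sec:eigen}.

\begin{proposition}\label{prop:eigen}
Under Assumption~\ref{hyp}, $H$ has no eigenvalue.
\end{proposition}

It applies as well to the Hamiltonian $H^a$ of any cluster $a$, acting on $L^2(X^a)$.

\begin{lemma}\label{lem:close}
We have $\mean(b_u)=0$, and consequently $\mean(K)=0$.
\end{lemma}

\begin{proof}
Fix a cluster $a$, a radius $r>0$, and $\eps>0$.

\medskip\noindent{\it Step 1.}
Let $P$ be the orthogonal projection of $L^2(X^a)$ onto the span of the Neumann eigenfunctions of the ball $\{|x^a|<r\}$ with eigenvalue at most $1/\eps$, extended by zero. It has finite rank, and
\begin{equation}\label{eq:neumann}
\int_{|x^a|\le r}|w|^2\le\<w,Pw\>+\eps\int_{|x^a|\le r}|\nabla w|^2,\qquad w\in H^1(X^a).
\end{equation}
We claim that there is an operator $B$, a finite real combination of operators $|\psi\>\<\psi|$ with $\psi\in C_c^\infty(X^a)$, such that
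\begin{equation}\label{eq:comm}
\big\|i[H^a,B]-P\big\|\le\eps.
\end{equation}
By linearity and density, it suffices to approximate in this way $P_0=|\varphi\>\<\varphi|$, with $\varphi\in C_c^\infty(X^a)$. Let $\varphi_\sigma=e^{i\sigma H^a}\varphi$ and $P_\sigma=|\varphi_\sigma\>\<\varphi_\sigma|$. Then
\[
B_T=-\int_0^T\Big(1-\frac\sigma T\Big)P_\sigma\,\dd\sigma\quad\text{satisfies}\quad i[H^a,B_T]=P_0-\frac1T\int_0^TP_\sigma\,\dd\sigma.
\]
The squared Hilbert--Schmidt norm of the last term is
\[
\frac1{T^2}\int_0^T\!\!\int_0^T|\<\varphi,\varphi_{\sigma-\sigma'}\>|^2\,\dd\sigma\,\dd\sigma'.
\]
It tends to zero as $T\to\infty$ by Wiener's theorem, since the spectral measure of $\varphi$ has no atom. We then replace $B_T$ by a Riemann sum, and each $\varphi_\sigma$ by an element of $C_c^\infty(X^a)$ close to it in the graph norm of $H^a$. This proves the claim.

\medskip\noindent{\it Step 2.}
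Let $r_B\ge r$ be such that the functions defining $B$ are supported in $\{|x^a|\le r_B\}$. We let $B$ act on $L^2(X)$ in the variable $x^a$. For $\rho\gg r_B$, set
\[
\chi(x)=\prod_{k\notin a}\zeta\Big(\frac{2(x_k-\bar x_a)}\rho\Big).
\]
This function does not depend on $x^a$. It satisfies $|\nabla\chi|\le C/\rho$ and $|x\cdot\nabla\chi|\le C$, and it equals $1$ when $|x^a|\le r$ and $\delta_a(x)\ge\rho$.

The potentials between two particles outside $a$ commute with $\chi B$. For $i\in a$ and $k\notin a$, we may subtract from their pair potential its value at $x_i=\bar x_a$ without changing the commutator. The difference is $\O(r_B/\rho)$ on $\supp\chi\cap\{|x^a|\le r_B\}$. Hence
\[
\frac{\dd}{\dd t}\<u,\chi Bu\>=\<u,\chi\,i[H^a,B]u\>+\RE\<u,B\nabla\chi\cdot(-i\nabla)u\>+\O(C_B/\rho),
\]
where $C_B$ does not depend on $\rho$. Writing $-i\nabla=(-i\nabla-x/t)+x/t$, we bound the middle term by $C_B(\sqrt K/\rho+1/t)$. In the same way,
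\[
\int_{|x^a|\le r}|\nabla_{x^a}u|^2\,\dd x\le4K+\frac{2r^2}{t^2}.
\]
Now \eqref{eq:neumann} and \eqref{eq:comm} yield
\[
\int_{|x^a|\le r}\chi|u|^2\le\frac{\dd}{\dd t}\<u,\chi Bu\>+4\eps(1+K)+C_B\Big(\frac{1+K}\rho+\frac1t\Big).
\]
The derivative of a bounded function has a bounded integral against $\dd t/t$. So there is $\rho(r)$, depending on $\eps$, such that for every cluster $a$,
\[
\mean\Big(\int_{|x^a|\le r,\ \delta_a(x)\ge\rho(r)}|u|^2\Big)\le5\eps\,(1+\mean(K)).
\]

\medskip\noindent{\it Step 3.}
By Lemma~\ref{lem:cover}, applied to the closest pair, $\{\delta(x)\le r\}$ is covered by at most $(N+1)2^N$ sets of the above form. Since $\mean(K)<\infty$ and $\eps$ is arbitrary, $\mean(\int_{\delta\le r}|u|^2)=0$. It follows that $\mean(b_u)\le Cr^{-\mu}$ for every $r$.
\end{proof}

\subsubsection{Superlinear separation}

\begin{proposition}\label{prop:sequence}
For every $r>0$, $\mean\big(\int_{\delta(z)\le r}|v|^2\dd z\big)=0$. In particular, there is a sequence $t_k\to\infty$ such that
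\[
K(t_k)+\int_{\delta(z)\le k}|v(t_k,z)|^2\,\dd z\to0.
\]
\end{proposition}

\begin{proof}
Fix a cluster $a$ and $r>0$. Let $\chi:X\to[0,1]$ be smooth with bounded derivatives, equal to $1$ on $\{|z^a|\le r,\ \delta_a\ge4Lr\}$, and supported in $\{|z^a|\le2r,\ \delta_a\ge2Lr\}$. Set
\[
\Theta(z)=\chi(z)z^a,\qquad G(t)=\frac1t\IM\int\bar v\,\Theta\cdot\nabla v\,\dd z,
\]
so that $|G|\le C\sqrt K$. The virial identity for \eqref{eq:v} reads, in orthonormal coordinates,
\begin{multline*}
t\dot G+G=\frac1{t^2}\sum_{p,q}\RE\int\d_p\Theta^q\,\d_p\bar v\,\d_qv-\frac1{4t^2}\int(\Delta\DIV\Theta)|v|^2\\
-\int\Theta\cdot\nabla_z\big(V_0(z)+U(tz)\big)|v|^2.
\end{multline*}
The cluster $a$ is isolated on $\supp\chi$. Thus $-\Theta\cdot\nabla V_0\ge c\chi$, and $|\Theta\cdot\nabla_z(U(tz))|\le Cb(tz)$ by \eqref{eq:Vbounds}. We infer
\[
c\int\chi|v|^2\le t\dot G+C\big(\sqrt K+K+b_u+t^{-2}\big).
\]
By Lemma~\ref{lem:energy}, $\int_1^T\dot G\,\dd t=\O(\sqrt{\ln T})$. By Lemma~\ref{lem:close} and the Cauchy--Schwarz inequality, the other terms have zero mean. Hence $\mean(\int\chi|v|^2)=0$, and we conclude by Lemma~\ref{lem:cover} with $\rho(r)=4Lr$.
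\end{proof}

\subsection{Proof of Theorem~\ref{theo:AC}}

We denote by $\Op(p)=p^w(z,-i\nabla/t)$ the Weyl quantization with semi-classical parameter $1/t$. For symbols bounded together with all their derivatives, we use the following facts \cite[Chapter~4]{Zw}. The operator $\Op(p)$ is bounded uniformly in $t\ge1$. We have $\Op(p)\Op(p')=\Op(pp')+\O(1/t)$, and this product is $\O(t^{-\infty})$ if the supports are disjoint. Finally, $p\ge0$ implies $\Op(p)\ge-C/t$ (sharp G{\aa}rding inequality).

\medskip\noindent{\it Step 1: an almost increasing observable.}
Let $\beta\in C^\infty(\R)$ be nonincreasing, equal to $1$ on $(-\infty,1]$ and to $0$ on $[2,\infty)$. For $0<\eta<\eta_0/8$, define
\[
j(z,q)=\beta\Big(\frac{\Phi(z+q)}\eta\Big)\beta(|q|^2),\qquad\chi(z)=\beta\Big(\frac{\Phi(z)}{4\eta}\Big),\qquad J(t)=\chi\Op(j)\chi.
\]
By \eqref{eq:Phibounds}, $j$ and $\chi$ are smooth with bounded derivatives, and $\supp\chi\subset\G$. If $\eta$ is small, then $\Phi(z)\le3\eta$ on $\supp j$. Thus $\chi=1$ near $\supp j$, and $J=\Op(j)+\O(t^{-\infty})$. For the same reason, the terms involving $[\Delta,\chi]$ are $\O(t^{-\infty})$ in the following computation:
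\[
D(t):=\d_tJ+i[\tilde H(t),J]=\frac1t\chi\Op(\mathcal Lj)\chi+\O(t^{-2}),
\]
where $\mathcal L=q\cdot\nabla_z-(q+\nabla\tilde V)\cdot\nabla_q$. The commutator with $\tilde V$ only involves derivatives of $\tilde V$, which are bounded by \eqref{eq:Vtilde}. Explicitly,
\begin{align*}
\mathcal Lj={}&-\frac1\eta\beta'\Big(\frac{\Phi(z+q)}\eta\Big)\beta(|q|^2)\,\nabla\Phi(z+q)\cdot\nabla\tilde V(t,z)\\
&-2\beta\Big(\frac{\Phi(z+q)}\eta\Big)\beta'(|q|^2)\big(|q|^2+q\cdot\nabla\tilde V(t,z)\big).
\end{align*}
On $\supp j$, we have $|\nabla\tilde V(t,z)-\nabla V_0(z+q)|\le C\delta(z+q)^{-1-\mu}$ and $|\nabla\tilde V|\le C\sqrt\eta$. For small $\eta$, the first line is nonnegative by Lemma~\ref{lem:Phi}, applied at $z+q$ with $F=-\nabla\tilde V(t,z)$. The second line is nonnegative because $|q|\ge1$ on its support. We fix such an $\eta$. The sharp G{\aa}rding inequality gives $C_1$ such that
\[
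D_+(t):=D(t)+C_1t^{-2}\ge0.
\]
The potentials of \eqref{eq:v} and \eqref{eq:vtilde} agree on $\supp\chi$. So if each of $v_1,v_2$ solves either one of these equations,
\begin{equation}\label{eq:heis}
\frac{\dd}{\dd t}\<v_1,Jv_2\>=\<v_1,Dv_2\>.
\end{equation}
This holds for Schwartz data at $t=1$, and in integrated form for all data in $L^2$, since $D(t)$ is bounded. Taking $v_1=v_2$, we find
\begin{equation}\label{eq:smooth}
\int_1^\infty\<v_1,D_+v_1\>\,\dd t\le C\|v_1(1)\|^2.
\end{equation}

\medskip\noindent{\it Step 2: $(1-J)v\to0$.}
Since $\eta$ is small, $j=1$ when $|q|\le1$ and $\Phi(z)\le\eta/2$. Therefore
\[
1-j\le\frac{2|q|^2}{1+|q|^2}+1-\beta\Big(\frac{4\Phi(z)}\eta\Big),
\]
and the sharp G{\aa}rding inequality yields
\[
\<v,(1-J)v\>\le4K(t)+\int_{\Phi\ge\eta/4}|v|^2+\frac Ct.
\]
The right hand side tends to zero along the sequence $t_k$ of Proposition~\ref{prop:sequence}. On the other hand, $\<v,(1-J)v\>+C_1/t$ is nonincreasing by \eqref{eq:heis}. Thus $\limsup_{t\to\infty}\<v,(1-J)v\>\le0$. As $(1-j)^2\le1-j$, we conclude that
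\begin{equation}\label{eq:Jv}
\|(1-J)v\|^2\le\<v,(1-J)v\>+\frac Ct,\quad\text{hence}\quad\|(1-J)v\|\to0.
\end{equation}

\medskip\noindent{\it Step 3: comparison with \eqref{eq:vtilde}.}
Let $v_1(t)=\tilde{\mathcal U}(t)g_1$ with $\|g_1\|=1$. For $t<t'$, \eqref{eq:heis}, \eqref{eq:smooth} and the Cauchy--Schwarz inequality for the nonnegative form $D_+$ give
\[
\big|\<v_1,Jv\>(t')-\<v_1,Jv\>(t)\big|\le C\Big(\int_t^\infty\<v,D_+v\>\Big)^{1/2}+\frac{C_1}t.
\]
The right hand side is independent of $g_1$, and tends to zero by \eqref{eq:smooth}. So $\tilde{\mathcal U}(t)^*J(t)v(t)$ converges in $L^2$ to some $g$. By \eqref{eq:Jv}, $v(t)-\tilde{\mathcal U}(t)g\to0$.

\medskip\noindent{\it Step 4: conclusion.}
If $g'$ is a Schwartz function, then $w=e^{-it\phi}\tilde{\mathcal U}(t)g'$ solves \eqref{eq:amp} with $\nu=1$. By Lemma~\ref{lem:HJ},
\[
\|\d_t(T_t^{-1}w)\|=\frac1{2t^2}\|\Delta w\|=\O(t^{-3/2}).
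\]
By density, the unitary operators $T_t^{-1}e^{-it\phi}\tilde{\mathcal U}(t)$ converge strongly on $L^2(X)$. Hence there is $f\in L^2(X)$ such that $v(t)-e^{it\phi}T_tf\to0$. For $t\ge t_0$, the set $Z_t(X\setminus\B)$ does not meet $\G$, by \eqref{eq:B}, while $Jv$ is supported in $\G$. Therefore
\[
\|f\|_{L^2(X\setminus\B)}\le\|T_tf\|_{L^2(X\setminus\G)}\le\|(1-J)v(t)\|+o(1)\to0.
\]
Thus $f\in L^2(\B)$ and $u_0=\Omega f$. In view of Proposition~\ref{prop:exist}, Theorem~\ref{theo:AC} is proved.\qed

\appendix

\section{On the absence of bound states}\label{sec:eigen}

We prove Proposition~\ref{prop:eigen} with the weighted virial argument of \cite{FH}. The argument is short here, because $V$ tends to $-\infty$ at infinity, apart from its local singularities.

Suppose that $H\psi=\lambda\psi$ with $\psi\in L^2(X)$. Since $C_c^\infty(X)$ is a core, \eqref{eq:Vbounds} and interior elliptic estimates give $\psi\in H^2_{\rm loc}(X)$. Testing the equation against $\psi$ times a cutoff, we get for $\rho\ge2$
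\begin{equation}\label{eq:cacc}
\int_{\rho\le|x|\le2\rho}|\nabla\psi|^2\le C\ln\rho\int_{\rho/2\le|x|\le4\rho}|\psi|^2.
\end{equation}
The last integrals are summable over $\rho=2^k$, while $\sum1/k=\infty$. So the left hand side tends to zero along some sequence $\rho\to\infty$.

For $\alpha\ge1$ and $0\le\eps\le1$, let
\[
F=\frac{\alpha\<x\>}{1+\eps\<x\>},\qquad\nabla F=gx,\qquad g=\frac\alpha{\<x\>(1+\eps\<x\>)^2}>0.
\]
Uniformly in $\eps$, we have $|(x\cdot\nabla)^2g|\le C\alpha$ and $\big|x\cdot\nabla|\nabla F|^2\big|\le C\alpha^2$. With $\mathcal A=x\cdot\nabla+n/2$, the function $w=e^F\psi$ solves
\[
-\tfrac12\Delta w+\big(V-\lambda-\tfrac12|\nabla F|^2\big)w+g\mathcal Aw+\tfrac12(x\cdot\nabla g)w=0.
\]

\noindent{\bf Case $\eps>0$.}
Here $F$ is bounded. Let $w_\rho=\theta(x/\rho)w$, where $\theta$ is smooth, equal to $1$ on the unit ball, and supported in the ball of radius $2$. Then $w_\rho$ solves the same equation, up to an error $\O(\rho^{-1})(|w|+|\nabla w|)$ supported in $\{\rho\le|x|\le2\rho\}$. We pair with $\mathcal Aw_\rho$ and with $w_\rho$, and take real parts. Along the above sequence,
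\begin{gather*}
\|\nabla w_\rho\|^2+2\int g|\mathcal Aw_\rho|^2=\int\Big(x\cdot\nabla V-\tfrac12x\cdot\nabla|\nabla F|^2+\tfrac12(x\cdot\nabla)^2g\Big)|w_\rho|^2+o(1),\\
\int\big(\lambda-V+\tfrac12|\nabla F|^2\big)|w_\rho|^2=\tfrac12\|\nabla w_\rho\|^2+o(1).
\end{gather*}
The function $x\cdot\nabla V$ is bounded, and $-V\ge c\ln\<x\>-C\ell$. We combine the two identities, use the relative bound for $\ell$, and apply Fatou's lemma:
\begin{equation}\label{eq:FH}
\int\Big(c\ln\<x\>+\tfrac12|\nabla F|^2\Big)|w|^2\le\int\Big(C\alpha-\tfrac12x\cdot\nabla|\nabla F|^2\Big)|w|^2.
\end{equation}
In particular, $\int\ln\<x\>|w|^2\le C\alpha^2\|w\|^2$. So half of the mass of $w$ lies in a ball which does not depend on $\eps$, and $\|w\|$ stays bounded as $\eps\to0$. Thus $e^{\alpha\<x\>}\psi\in L^2(X)$ for every $\alpha$.

\smallbreak\noindent{\bf Case $\eps=0$.}
By the previous case and \eqref{eq:cacc}, $w\in H^1(X)$. Hence \eqref{eq:FH} still holds. Now $x\cdot\nabla|\nabla F|^2\ge0$, so
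\[
\int\frac{|x|^2}{\<x\>^2}|w|^2\le\frac C\alpha\|w\|^2.
\]
Given $r>0$, for $\alpha$ large half of the mass of $w$ lies in $\{|x|\le r\}$. This gives
\[
\int e^{2\alpha(\<x\>-\<r\>)}|\psi|^2\le2\|\psi\|^2.
\]
Letting $\alpha\to\infty$, we see that $\psi=0$ for $|x|>r$. As $r$ is arbitrary, $\psi=0$.\qed

\section{Study of the perturbed gradient flow}\label{sec:ODE}

We prove Lemma~\ref{lem:ODE}. Recall that $z\mapsto y(s;z)$ is a diffeomorphism of $X$ for each $s$.

\subsection{Convergence}

We follow the argument of {\L}ojasiewicz \cite{Lo}. Consider a solution of \eqref{eq:gradflow}, for $s$ large and as long as it stays in a given compact subset of $\{\delta>0\}$. Set
\[
h=W(y)+C_2e^{-2\mu s},\qquad\omega=|\nabla W(y)|+e^{-\mu s}.
\]
By \eqref{eq:r}, for $C_2$ large we have $h'\le-\omega^2/4$ and $|y'|\le C\omega$. Since $W$ is real analytic, each $y_*\in\mathcal C$ is the center of a closed ball $B_*\subset\{\delta>0\}$ on which
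\[
|W-W(y_*)|^\vartheta\le C|\nabla W|,\quad\text{for some }\vartheta\in[1/2,1).
\]
As long as $y\in B_*$ and $h>W(y_*)$, we then have $(h-W(y_*))^\vartheta\le C\omega$, hence
\begin{equation}\label{eq:length}
|y'|\le-C\frac{\dd}{\dd s}\big(h-W(y_*)\big)^{1-\vartheta}.
\end{equation}

Let $z\in\B$. Then $h$ is bounded below, so $\int^\infty\omega^2<\infty$. Thus $y(s_k)\to y_*\in\mathcal C$ along a sequence $s_k\to\infty$, and $h$ decreases strictly to $W(y_*)$. By \eqref{eq:length}, the length of the trajectory between time $s_k$ and its exit from $B_*$ tends to zero as $k\to\infty$. So for large $k$ the trajectory never leaves $B_*$, and it converges to $y_*$. This defines $Y$, which is measurable as a pointwise limit.

Now let $y_*$ be a local minimizer, and shrink $B_*$ so that $W\ge W(y_*)$ on $B_*$. Then $h>W(y_*)$ in $B_*$. By \eqref{eq:length}, any trajectory which is close enough to $y_*$ at a large time $s_0$ stays in a prescribed neighborhood of $y_*$ for all $s\ge s_0$. The corresponding labels form a nonempty open subset of $\B$. This proves (c).

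\subsection{Unstable configurations}

Let $y_*\in\mathcal C\setminus\mathcal C_+$ and $M_*=\nabla^2W(y_*)$. Split $X=X_-\oplus X_+$ into spectral subspaces, with $M_*\le-\gamma<0$ on $X_-\ne\{0\}$ and $M_*\ge0$ on $X_+$. By \eqref{eq:r}, there exist an open ball $B_*$ centered at $y_*$ and a time $s_*$ with the following property. If two solutions stay in $B_*$ for $s\ge k$, where $k\ge s_*$, their difference $p$ satisfies $|p'+M_*p|\le\gamma|p|/8$. Then $\Gamma=|p_-|^2-|p_+|^2$ satisfies
\[
\Gamma'\ge2\gamma|p_-|^2-\frac\gamma4|p|^2\ge\gamma\Gamma.
\]
Since $\Gamma$ is bounded, $\Gamma(k)\le0$. Thus the positions at time $k$ of the solutions which stay in $B_*$ from then on lie in a Lipschitz graph over $X_+$. They form a null set, and so do the corresponding labels. Countably many such balls cover $\mathcal C\setminus\mathcal C_+$, and $k$ may be taken to be an integer. Hence $Y^{-1}(\mathcal C\setminus\mathcal C_+)$ is a null set, which proves (b).\qed

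\end{document}
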